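\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbb{R}}
\newcommand\WF{\operatorname{WF}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Id{\operatorname{Id}}
\newcommand\pp{\operatorname{spec}_{pp}}
\newcommand\Cc{C_c^\infty}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\bF{\mathbf{F}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Many-body scattering matrices]{Factorization and Fourier integral
structure of many-body scattering matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the singularities of the scattering operator of an $N$-body
Hamiltonian with Schwartz interactions, for every $N$. If no proper subsystem
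has a bound state, then near every point of its wave front relation this
operator is, modulo smoothing terms, a finite sum of products of the
scattering operators of the subsystems and their inverses, with one product
for each broken ray. In the presence of bound states the same holds along
rays whose clusters cannot decay. For non-glancing rays with binary or
diffractive collisions, the products are Fourier integral operators at each
fixed energy, and we find their symbols. As an application, we show that the
singularities of the free-to-free S-matrix at one energy determine
exponentially decaying pair potentials, whatever the bound states are.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we compute the singularities of the scattering matrices of an
$N$-body Hamiltonian. Their possible location is known from the work of Vasy
\cite{V1,V2}: an incoming and an outgoing line can belong to the wave front
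relation only if a broken ray joins them. We show that such a ray contributes
the product of the scattering operators of the subsystems which collide along
it. From this we deduce a description of the S-matrices as finite sums of
Fourier integral operators, and we solve the inverse problem at fixed energy
for exponentially decaying pair potentials.

The Fourier integral structure of the S-matrix was established by Melrose and
Zworski \cite{MZ} in the two-body setting, and by Vasy \cite{V3} and Hassell
\cite{Has} for three bodies. An extension to more bodies, in the absence of
bound states, is suggested in \cite{V4}. As far as we know, for $N\geq4$ the
information available on the singularities has been the upper bound of
\cite{V1,V2} and smoothness results such as those of \cite{Sk1,Bo}. Three new
things happen when $N\geq 4$. More than two particles can collide far from
the center of mass. A cluster can be bound in one collision and broken up in
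a later one. Finally, particles which are not bound can travel together
between two collisions.

We use essentially the notation of \cite{V1}. Let $X_a$, $a\in I$, be a finite
family of subspaces of $X=\R^n$, closed under intersections, with $X_0=X$ and
$X_1=\{0\}$. Let $X^a=X_a^\perp$ and $n_a=\dim X_a$, and write
$x_a=\pi_ax$, $x^a=\pi^ax$ for the orthogonal projections. We put $a\leq b$
if $X^a\subset X^b$, and we call $a$ \emph{binary} if it is minimal in
$I\setminus\{0\}$. For $x\in X$ let $X_{a(x)}$ be the smallest plane of the
family which contains $x$, and let
\[
X_a'=\{x:\ a(x)=a\},\qquad O_a=\{x:\ a(x)\leq a\}.
\]
The set $O_a$ is open. Throughout the paper
\[
H=\Delta+\sum_{a\neq0}V_a(x^a),\qquad \Delta\geq0,\qquad
V_a\in\mathcal S(X^a;\R).
\]
We write $H_a=\Delta+\sum_{b\leq a}V_b=H^a+\Delta_a$. Here the subsystem
Hamiltonian $H^a$ acts on $L^2(X^a)$, $H^0=0$, and $\Delta_a$ is the
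Laplacian of $X_a$. Let $I_a=H-H_a$ and
\[
\Lambda_a=\bigcup_{b<a}\pp(H^b),\qquad \Lambda_a'=\Lambda_a\cup\pp(H^a).
\]
The set $\Lambda_a'$ is a closed countable subset of $(-\infty,0]$, and $H^a$
satisfies the strict Mourre estimate on its complement. The essential
spectrum of $H^a$ starts at $\inf\Lambda_a$ (with $\inf\emptyset=+\infty$),
and eigenfunctions with eigenvalue below it are Schwartz. For these facts see
\cite{PSS,FH,DG}.

A \emph{channel} is a pair $\alpha=(c,\varepsilon)$ with
$\varepsilon\in\pp(H^c)$. Let $P_\alpha$ be the eigenprojection of $H^c$,
tensored with the identity of $L^2(X_c)$, and let $\cH_\alpha\subset L^2(X)$
be its range. The channel is \emph{discrete} if $c\neq1$ and
$\varepsilon<\inf\Lambda_c$. The free channel $0=(0,0)$ is discrete. Define
$W_a^\pm$ on $\bigoplus\cH_\alpha$ as the strong limit of
$e^{itH_a}e^{-itH_c}$, $t\to\pm\infty$, on the summands with $c\leq a$, and as
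zero on the others. By asymptotic completeness \cite{SS,Gr,DG}, $W_a^\pm$ maps
the former summands unitarily onto $L^2(X)$. We put
\[
S_a=(W_a^+)^*W_a^-,\qquad W^\pm=W_1^\pm,\qquad S=S_1.
\]
Then $S_a=S^a\otimes\Id$, where $S^a$ is the scattering operator of $H^a$.

In the momentum representation, the block $S_{\beta\alpha}$ is a direct
integral of S-matrices $S_{\beta\alpha}(\lambda)$. These act between the
spheres
\[
\Sigma_\alpha(\lambda)=\{\xi\in X_c:\ |\xi|^2+\varepsilon=\lambda\},\qquad
d\mu=\delta(|\xi|^2+\varepsilon-\lambda)\,d\xi .
\]
We consider their kernels over the regular directions,
$\Sigma'_\alpha(\lambda)=\Sigma_\alpha(\lambda)\cap X_c'$. There they are
defined for every $\lambda\notin\Lambda_1'$ (Corollary~\ref{cor:fixed}). Up to
a constant and the antipodal map, $S_{00}(\lambda)$ is the operator studied in
\cite{V1}. A \emph{trajectory} in the channel $\alpha$ is a curve
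$q(t)=y+2t\xi$ with $y\in X_c$ and $\xi\in X'_c$; its energy is
$|\xi|^2+\varepsilon$. We identify $T^*\Sigma_\alpha'(\lambda)$ with the set of
oriented lines traced by trajectories of energy $\lambda$. The zero section
consists of the lines through the origin.

\begin{Def}\label{def:ray}
A \emph{ray} of energy $\lambda$ is a Lipschitz curve $x(t)$ in $X$ with the
following properties.
\begin{enumerate}
\item[(i)] For each $a$, $x_a(t)$ is affine on every interval during which
$x(t)\in O_a$. In particular, the momentum $\xi(t)=\frac12\dot x_a(t)$, with
$a=a(x(t))$, is defined for all $t$.
\item[(ii)] For almost every $t$,
$\lambda-|\xi(t)|^2\in\Lambda'_{a(x(t))}$.
\end{enumerate}
A ray goes from $q$ to $q'$ if it equals $q(t)$ for $t\ll0$ and $q'(t)$ for
$t\gg0$.
\end{Def}

This is a Euclidean form of the generalized broken bicharacteristics of
\cite{V1,V2}. A ray is a \emph{polygon} if there are times $s_1<\dots<s_k$
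such that on the $j$th complementary interval, $0\leq j\leq k$, it stays in
one stratum $X'_{c_j}$, while the vertices $x_j=x(s_j)$ lie in $X'_{a_j}$ with
$a_j>c_{j-1},c_j$. The $j$th segment has a constant momentum $\xi_j$, and
$\pi_{a_j}\xi_j=\pi_{a_j}\xi_{j-1}$. Let $\varepsilon_j=\lambda-|\xi_j|^2$. The
polygon is \emph{stable} if $\varepsilon_j\leq\inf\Lambda_{c_j}$ for all $j$.
A segment with strict inequality lies in the discrete channel
$\alpha_j=(c_j,\varepsilon_j)$. A segment with equality is called
\emph{glancing}.

Singularities in momentum space correspond to large distances, so we rescale.
After conjugation by a dilation,
\[
H=h^2\Delta+\sum V_a(x^a/h),\qquad p=hD_x,\qquad U_a(t)=e^{-itH_a/h},\qquad
U(t)=U_1(t).
\]
In the momentum representation the $S_a$ do not depend on $h$. We write
$K\equiv K'$ if $\|K-K'\|=O(h^\infty)$. We say that $K=K'$
\emph{microlocally at} $(q',q)$ if $B'KB\equiv B'K'B$ whenever
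$B=b^w(x_c,p_c)P_\alpha$ has its symbol supported close enough to $(y,\xi)$,
and $B'$ is a similar operator for $q'$. For operators independent of $h$, and
$(y',y)\neq0$, this means that the difference of the momentum space kernels is
microlocally smooth in the usual sense.

A \emph{cutoff} at $(x,\xi)$, where $x\in X_c'$ and $\xi\in X_c$, is an
operator $Q=\chi(x)g(p_c)$, with $\chi\in\Cc(O_c)$ equal to $1$ near $x$ and
$g\in\Cc(X_c)$ equal to $1$ near $\xi$. The letter $f$ always denotes a real
function in $\Cc(\R)$ which equals $1$ near $\lambda$. A \emph{localizer} for
a segment in $X_c'$ is a finite product of operators
$U_c(-t)f(H_c)Qf(H_c)U_c(t)$, where $Q$ is a cutoff at a point
$(x(t),\xi(t))$ of the segment.

\begin{thm}\label{thm:fact}
Let $q$, $q'$ be trajectories of energy $\lambda$ in discrete channels.
Suppose that the set $\Gamma(q',q)$ of rays from $q$ to $q'$ is finite and
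consists of stable polygons. Then, microlocally at $(q',q)$,
\begin{equation}\label{eq:fact}
S=\sum_{\gamma\in\Gamma(q',q)}S_{a_k}\tilde B_{k-1}S_{a_{k-1}}\cdots\tilde
B_1S_{a_1},\qquad \tilde B_j=(W^-_{c_j})^*B_jW^+_{c_j},
\end{equation}
where $B_j$ is a localizer for the $j$th segment of $\gamma$, whose supports
can be taken arbitrarily small.

If no proper subsystem has a bound state, i.e.\ $\pp(H^a)=\emptyset$ for
$a\neq0,1$, then the hypothesis holds for all $q$ and $q'$.
\end{thm}

A ray without vertices contributes the identity. On a segment in a discrete
channel, $\tilde B_j$ is just a pseudo-differential cutoff. On a glancing
segment it is a microlocalization of $(W^-_{c_j})^*W^+_{c_j}=S_{c_j}^{-1}$,
which corrects for the fact that the interaction inside $c_j$ is counted at
both ends. Formulas of this shape, inverses included, belong to the postulates
and formal consequences of axiomatic S-matrix theory
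\cite{Cu,IS,Ia}. Theorem~\ref{thm:fact} derives them from the Schr\"odinger
equation, in the $C^\infty$ category.

Now consider a polygon whose segments lie in discrete channels. We call its
$j$th vertex \emph{elementary} if, with $a=a_j$, the internal energy
$\sigma_j=\lambda-|\pi_a\xi_j|^2$ is not in $\Lambda_a'$, and one of the
following holds.
\begin{itemize}
\item $a$ is binary.
\item The vertex is \emph{diffractive}: every ray of $H^a$ with energy
$\sigma_j$, incoming momentum $\pi^a\xi_{j-1}$ in the channel $\alpha_{j-1}$,
and outgoing momentum $\pi^a\xi_j$ in the channel $\alpha_j$, has both
asymptotic lines passing through the origin.
\end{itemize}
The second condition says that the collision cannot be opened up into a
sequence of simpler ones. The same distinction occurs for the wave equation on
manifolds with corners \cite{MVW}. Let $\kappa_j(\zeta',\zeta)$ be the kernel
of $S^a_{\alpha_j\alpha_{j-1}}(\lambda-|\pi_a\zeta|^2)$ at
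$(\pi^a\zeta',\pi^a\zeta)$, with the identity subtracted if $a$ is binary. We
shall see that it is smooth near $(\xi_j,\xi_{j-1})$. We cut it off to a small
neighborhood of this point.

\begin{thm}\label{thm:FIO}
Let $\lambda\notin\Lambda_1'$, let $\alpha$, $\beta$ be discrete channels, and
let $\ell\in T^*\Sigma'_\alpha(\lambda)\setminus0$,
$\ell'\in T^*\Sigma'_\beta(\lambda)\setminus0$. Suppose that, up to
translations in time, there are finitely many rays from $\ell$ to $\ell'$, and
that all of them are polygons with segments in discrete channels and
elementary vertices. Then, microlocally near $(\ell',\ell)$,
$S_{\beta\alpha}(\lambda)$ is the sum over these rays $\gamma$ of the
operators with kernels
\begin{equation}\label{eq:Cut}
F_\gamma(\zeta_k,\zeta_0)=\int\prod_{j=k}^{1}
\delta\big(\pi_{a_j}(\zeta_j-\zeta_{j-1})\big)\,\kappa_j(\zeta_j,\zeta_{j-1})
\,d\mu(\zeta_1)\cdots d\mu(\zeta_{k-1}),
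\end{equation}
where $\zeta_j\in\Sigma_{\alpha_j}(\lambda)$. If $\gamma$ is not deflected at
some binary vertices, one must add the terms in which any set of these
vertices is omitted.

Near $(\ell',\ell)$, $F_\gamma$ is a classical Fourier integral operator of
order
\begin{equation}\label{eq:order}
\sum_{j=1}^k\Big(\frac{n_{a_j}}2-\frac{n_{c_{j-1}}+n_{c_j}-2}{4}\Big).
\end{equation}
Its canonical relation consists of the pairs of ends of the nearby polygons
with the same vertex planes and channels. Its principal symbol at
$(\ell',\ell)$ is
$\kappa_k(\xi_k,\xi_{k-1})\cdots\kappa_1(\xi_1,\xi_0)$ times a non-zero scalar
which depends only on the geometry of $\gamma$.
\end{thm}

Thus a collision of free particles lowers the order by
$(\dim X^{a_j}-1)/2$. Also, the upper bound of \cite{V1,V2} is attained
whenever the ray is unique, it is deflected at each vertex, and the product of
the amplitudes is non-zero. For particles, the hypothesis of the theorem holds
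outside a set of high codimension.

\begin{cor}\label{cor:generic}
Let $H$ describe $N\geq3$ particles in $\R^d$, $d\geq2$, with the center of
mass removed, and let $\lambda>0$. There is a closed conic semi-algebraic set
$Z\subset T^*\Sigma_0'(\lambda)$ of codimension at least $2d-1$, independent
of the potentials, with the following property. Near any $(\ell',\ell)$ with
$\ell\notin Z$ and $\ell'$ not in the zero section, $S_{00}(\lambda)$ is a
finite sum of classical Fourier integral operators \eqref{eq:Cut} involving
only binary collisions. A term with $k$ collisions has order $-k(d-1)/2$.
\end{cor}

There is no assumption on bound states here. For $N=3$, $Z$ is the zero
section, and we recover the description of $S_{00}(\lambda)$ in \cite{V3}.
Remark~\ref{rem:linked} shows that $Z$ does not swallow the contributions of
multiple scattering.

Our last result concerns the inverse problem. For $N$ bodies the pair
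potentials have been recovered from the high energy limit of $S$, see e.g.\
\cite{EW}. At fixed energy, the three-body case follows from \cite{V3}, as
explained in \cite{V4}; see \cite{UV} for two-cluster data at low energies and
small potentials.

\begin{thm}\label{thm:inv}
Let $H$ and $\tilde H$ have the same collision planes, with $n_a-n_b\geq2$
whenever $a<b$. Fix $\lambda>0$, and let $D$ be the kernel of
$S_{00}(\lambda)-\tilde S_{00}(\lambda)$ on
$\Sigma_0'(\lambda)\times\Sigma_0'(\lambda)$.
\begin{enumerate}
\item[(i)] If $D$ is smooth, then $S^a_{00}(\sigma)=\tilde S^a_{00}(\sigma)$
for all $a\neq0,1$ and all $\sigma\in(0,\lambda)$.
\item[(ii)] If $D$ is smooth near a single point of the diagonal, then
$V_a=\tilde V_a$ for every binary $a\neq1$ for which both potentials decay
exponentially.
\end{enumerate}
\end{thm}

So for $N\geq3$ particles in $\R^d$, $d\geq2$, with exponentially decaying
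pair potentials, the Hamiltonian is determined by the singularities of
near-forward scattering at one energy and around one direction.

We point out what is not proved. Our potentials are Schwartz, whereas the
bound of \cite{V1} allows Coulomb tails and curved geometry. Along glancing
rays, and at multiple collisions which are not diffractive, we obtain the
factorization \eqref{eq:fact} but no symbol calculus.

We do not construct a parametrix for the Poisson operator. After rescaling,
$S$ is microlocally given by the propagator over a finite time, and near each
point this is the propagator of some $H_a$. The main task is to show that no
path other than the rays of $\Gamma(q',q)$ contributes. For this we need a
semiclassical counterpart of the propagation theorems of \cite{V1,V2}, and we
give a short proof of it, by repeated bisection of the time interval, from the
escape estimates of Hunziker, Sigal and Soffer \cite{HSS}.

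Section~\ref{sec:rays} contains the facts about rays that we need. In
Section~\ref{sec:WF} we introduce the wave front set, and in
Section~\ref{sec:prop} we prove the propagation theorem.
Theorem~\ref{thm:fact} is proved in Section~\ref{sec:fact},
Theorem~\ref{thm:FIO} and its corollary in Section~\ref{sec:FIO}, and
Theorem~\ref{thm:inv} in Section~\ref{sec:inv}. In
Sections~\ref{sec:rays}--\ref{sec:fact} we allow the smallest plane $X_1$ to
be non-zero. The results then also apply to $H_a$, with the planes $X_b$,
$b\leq a$.

\section{Many-body geometry and broken rays}\label{sec:rays}
A Lipschitz function has derivative zero at almost every point of its zero
set. Hence a ray satisfies $\dot x=2\xi$ almost everywhere. While it stays in
$O_a$, the vector $\pi_a\xi$ is constant, and $x^a(t)$ is a ray of $H^a$ with
energy $\lambda-|\pi_a\xi|^2$.

\begin{lemma}\label{lem:convex}
Let $x(t)$ be a ray of energy $\lambda$.
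\begin{enumerate}
\item[(a)] The function $x\cdot\xi$ is Lipschitz, and almost everywhere
$(|x|^2)'=4x\cdot\xi$ and $(x\cdot\xi)'=2|\xi|^2$. If
$\lambda\notin\Lambda_1'$, then $x\cdot\xi$ is strictly increasing and
$|x|^2$ is strictly convex.
\item[(b)] A ray of $H^c$ with energy at most $\inf\Lambda_c+\delta^2$ has
speed at most $2\delta$.
\item[(c)] If $x(t_0)\in X_c'$ and $\lambda-|\xi(t_0)|^2\leq\inf\Lambda_c$,
then the ray follows the line $x(t_0)+2(t-t_0)\xi(t_0)$, in both directions,
for as long as this line stays in $X'_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t$ and let $a=a(x(t))$. For $s$ near $t$,
\[
x(s)\cdot\xi(s)=x(t)\cdot\xi(t)+2(s-t)|\xi(t)|^2+x^a(s)\cdot\xi(s).
\]
The last term is $O(|s-t|)$, with a constant independent of $t$, and it is
$o(|s-t|)$ for almost every $t$. Since
$|\xi|^2\geq\operatorname{dist}(\lambda,\Lambda_1')$ almost everywhere, (a)
follows. In (b), the momentum is zero at the origin of $X^c$. At almost every
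other time the ray is in a stratum $b<c$, and
$\Lambda'_b\subset\Lambda_c$ gives $|\xi|\leq\delta$. For (c), apply (b) to
$x^c(t)$ with $\delta=0$.
\end{proof}

A polygon satisfies $x_{j+1}-x_j=\tau_j\xi_j$ with $\tau_j>0$, and $\xi_j$
lies neither in $X_{a_j}$ nor in $X_{a_{j+1}}$. The next lemma uses only these
relations and the conservation of $\pi_{a_j}\xi$. It is a form of the
convexity of the length functional, cf.\ \cite{FKM}.

\begin{lemma}\label{lem:unique}
Two polygons with the same vertex planes $X_{a_j}$, the same $|\xi_j|$, and
the same first and last vertices coincide between these vertices. In
particular, a polygon is determined, up to translation in time, by its
asymptotic lines, the $a_j$ and the $|\xi_j|$.
\end{lemma}

\begin{proof}
Mark the second polygon with tildes, and let
$\delta x_j=x_j-\tilde x_j\in X_{a_j}$ and $\delta\xi_j=\xi_j-\tilde\xi_j$.
Then $\delta x_1=\delta x_k=0$, and $\delta\xi_j-\delta\xi_{j-1}$ is
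orthogonal to $X_{a_j}$ for $1<j<k$. Summation by parts gives
\[
0=\sum_{j=1}^{k-1}\delta\xi_j\cdot(\delta x_{j+1}-\delta x_j)
=\frac12\sum_{j=1}^{k-1}(\tau_j+\tilde\tau_j)|\delta\xi_j|^2 .
\]
So the momenta agree. A line with direction $\xi_j$ meets $X_{a_{j+1}}$ at
most once, so the vertices agree too. For the same reason, the asymptotic
lines determine $x_1$ and $x_k$.
\end{proof}

Call a curve \emph{elastic} if it satisfies Definition~\ref{def:ray}(i) and
has constant speed. Bounds like the following are known from \cite{BFK,V2}. We
include the short argument.

\begin{lemma}\label{lem:finite}
An elastic curve is a polygon, and the number of its vertices is bounded by a
constant depending only on the planes.
\end{lemma}

\begin{proof}
We use induction on the number of planes. We may assume that $X_1=\{0\}$ and
that the speed is positive. The identities in Lemma~\ref{lem:convex}(a) use
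only (i). They give $|x|^2=\rho^2+s^2$, where $s$ is arclength and
$\rho\geq0$. If $\rho=0$, the curve is radial, with at most one vertex. If
$\rho>0$, the curve $x/|x|$ has speed $\rho/(\rho^2+s^2)$, and hence length at
most $\pi$. The open sets $O_a$, $a\neq1$, cover the unit sphere. So the curve
splits into boundedly many pieces, each contained in one such $O_a$. On such a
piece $x_a$ is affine and $x^a$ is elastic for a smaller family of planes.
\end{proof}

This proves the last assertion of Theorem~\ref{thm:fact}. Indeed, if no proper
subsystem has a bound state, then $\lambda>0$ and $\Lambda_a'=\{0\}$ for
$a\neq1$, so every ray is elastic. It is thus a polygon with all
$\varepsilon_j=0$, and so it is stable. The set $\Gamma(q',q)$ is finite by
Lemmas~\ref{lem:unique} and \ref{lem:finite}.

\section{The wave front set}\label{sec:WF}
We start with three estimates which localize the propagator. All the functions
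$f$ will be supported in a fixed bounded interval.

Let $B$ be either $e\cdot x$ with $|e|=1$, or $A=\frac12(x\cdot p+p\cdot x)$.
If $K$ is a $\Cc$ function of $H$ or of $x$, then
$\operatorname{ad}_B^kK=O(h^k)$ for every $k$. Let $\phi$, $\phi_1$ be smooth
and constant near $\pm\infty$, with $\phi_1\geq1$ on a neighborhood of
$\supp\phi$. The usual commutator expansion \cite{HSS,DG} gives
\begin{equation}\label{eq:comm}
\|[\phi(B),K]u\|\leq Ch\|\phi_1(B)u\|+O(h^\infty)\|u\|.
\end{equation}
The following lemma is a version of \cite[Theorem 1.1]{HSS}.

\begin{lemma}\label{lem:HSS}
Let $G=F(H)$, where $F\in\Cc(\R;\R)$ and $F(s)=s$ near $\supp f$. Let $\Pi$ be
either $\Id$ or $f_1(H)$, with $f_1=1$ on $\supp f$. Suppose that
$\Pi\frac ih[G,B]\Pi\geq\theta\Pi^2$ for some $\theta\in\R$. Then
\[
1_{\{B\leq b'\}}U(t)f(H)1_{\{B\geq b\}}\equiv0\qquad\text{if }t\geq0,\quad
b'<b+\theta t .
\]
\end{lemma}

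\begin{proof}
Let $u=U(t)f(H)1_{\{B\geq b\}}u_0$ with $\|u_0\|=1$, and let
$B_t=B-\theta t$. Consider functions $\phi\geq0$ supported in $(-\infty,b)$,
with $\phi'=-\psi^2$, $\psi\in\Cc(\R)$. For each of them choose another such
function $\phi_1$ which is at least $1$ near $\supp\phi$. The commutator
expansion gives
\[
\frac d{dt}\langle\phi(B_t)u,u\rangle=
-\big\langle(\tfrac ih[G,B]-\theta)\psi(B_t)u,\psi(B_t)u\big\rangle
+O(h)\|\phi_1(B_t)u\|^2+O(h^\infty).
\]
Since $\Pi u=u$, by \eqref{eq:comm} we may replace $\psi(B_t)u$ by
$\Pi\psi(B_t)u$ with errors of the same form. The first term is then
non-positive. At $t=0$ we have $\langle\phi(B)u,u\rangle=O(h^\infty)$. By
induction on $N$, $\langle\phi(B_t)u,u\rangle=O(h^N)$ for all such $\phi$,
locally uniformly in $t$.
\end{proof}

\begin{lemma}\label{lem:local}
There is $v>0$ such that the following holds for all $\chi\in\Cc(X)$.
\begin{enumerate}
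\item[(a)] If $\chi'$ is bounded and its support is at distance greater than
$v|t|$ from $\supp\chi$, then $\chi'U_a(t)f(H_a)\chi\equiv0$ for every $a$.
\item[(b)] If the closed $v|t|$-neighborhood of $\supp\chi$ lies in $O_a$,
then $U(t)f(H)\chi\equiv U_a(t)f(H_a)\chi$. In particular
$f(H)\chi\equiv f(H_a)\chi$ for $\chi\in\Cc(O_a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:HSS} to $H_a$ with $B=e\cdot x$, $\Pi=\Id$ and
$\theta=-v$, where $v$ bounds $h^{-1}[G,B]$. Then split $\chi$ into pieces of
small support, and cover $\supp\chi'$ by finitely many half-spaces for each
piece. Negative times follow by complex conjugation.

On compact subsets of $O_a$ we have $I_a=O(h^\infty)$. Commuting cutoffs
through the resolvent, we get
$I_a(H_a-z)^{-1}\chi=O(h^N|\operatorname{Im}z|^{-N-1})$ for bounded $z$ and
every $N$. The Helffer--Sj\"ostrand formula now gives (b) for $t=0$. The
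general case follows from (a) and Duhamel's formula.
\end{proof}

\begin{lemma}\label{lem:escape}
If $\sigma\notin\Lambda_a'$, there are $\nu>0$ and $f_1\in\Cc(\R)$, equal to
$1$ near $\sigma$, such that for every $t>0$
\[
1_{\{|x^a|\leq\nu t\}}e^{-itH^a/h}f_1(H^a)1_{\{|x^a|\leq\nu t\}}\equiv0 .
\]
\end{lemma}

\begin{proof}
For $a=0$ take $f_1(0)=0$. Otherwise work on $X^a$. By the Mourre estimate,
Lemma~\ref{lem:HSS} applies to $H^a$ with $B=A$, some $\theta>0$, and $f_1$ of
small support. Let $f_2=1$ on $\supp f_1$. It suffices to show that
\begin{equation}\label{eq:Aloc}
1_{\{|A|\geq C_0r\}}f_2(H^a)1_{\{|x|\leq r\}}\equiv0
\end{equation}
with $C_0$ independent of $r>0$, for then we can take $\nu<\theta/2C_0$.

Let $w=f_2(H^a)1_{\{|x|\leq r\}}w_0$ with $\|w_0\|=1$. Let
$K=\chi(x/r)f_3(H^a)$, where $\chi\in\Cc$ is $1$ near the unit ball and
$f_3=1$ on $\supp f_2$. Then $Kw=w+O(h^\infty)$, and $\|AK\|\leq C_1r$ for
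small $h$. Take $\phi$, $\phi_1$ as in \eqref{eq:comm}, both supported in
$\{|s|>2C_1r\}$, with $0\leq\phi_1\leq1$. Then
\[
\phi(A)w=\phi_1(A)K\phi(A)w+\phi_1(A)[\phi(A),K]w+O(h^\infty),\qquad
\|\phi_1(A)K\|\leq\tfrac12 .
\]
Hence $\|\phi(A)w\|\leq Ch\|\phi_1(A)w\|+O(h^\infty)$. Iteration gives
\eqref{eq:Aloc} with $C_0=3C_1$.
\end{proof}

As in \cite{V1}, we microlocalize in the compressed phase space
\[
\dot T=\{(x,\xi):\ x\in X,\ \xi\in X_{a(x)}\}.
\]
A basis of neighborhoods of $(x_0,\xi_0)$, with $a=a(x_0)$, is given by the
sets $\{|x-x_0|<r,\ |\pi_a\xi-\xi_0|<r\}$ with $r$ small. The map
$(x,\xi)\mapsto(x,\pi_{a(x)}\xi)$ from $X\times X$ to $\dot T$ is continuous,
so the sets $\{|x|\leq R,\ |\xi|\leq R\}$ are compact in $\dot T$. A cutoff
$Q=\chi(x)g(p_a)$ is a standard semiclassical pseudo-differential operator
whose symbol has bounded derivatives. We regard its support as the subset of
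$\dot T$ where $x\in\supp\chi$ and $\pi_a\xi\in\supp g$. If $Q=1$ near the
support of $Q_1$, then $QQ_1\equiv Q_1Q\equiv Q_1$.

\begin{Def}
Let $K=K_h$ be a bounded family of operators. We say that
$(m',m)\in\dot T\times\dot T$ is not in $\WF(K)$ if $Q'KQ\equiv0$ for some
cutoffs $Q'$ at $m'$ and $Q$ at $m$.
\end{Def}

The set $\WF(K)$ is closed, and it is not enlarged if $K$ is multiplied by a
cutoff. By Lemma~\ref{lem:local}, and since $f(H_a)$ commutes with $p_a$,
$\WF(f(H))$ lies in the diagonal. We call $K$ \emph{proper} if for each
$\chi\in\Cc(X)$ there is $\chi'\in\Cc(X)$ with $K\chi\equiv\chi'K\chi$. The
operators $U(t)f(H)$ are proper.

\begin{lemma}\label{lem:comp}
Suppose that $K_2$ is proper and $K_2\equiv f(H)K_2$. If
$(m',m)\in\WF(K_1K_2)$, then there is $m''$ with $(m',m'')\in\WF(K_1)$ and
$(m'',m)\in\WF(K_2)$. Its momentum is bounded by a constant $R$ which depends
only on the interval containing $\supp f$.
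\end{lemma}

\begin{proof}
Choose $R$ with $(R-1)^2>\max\supp f+\sum\|V_a\|_\infty$. If
$\chi\in\Cc(O_a)$, and $g\in\Cc(X_a)$ equals $1$ for $|\xi_a|\leq R-1$, then
\begin{equation}\label{eq:ell}
\chi f(H)\equiv\chi f(H_a)=\chi g(p_a)f(H_a).
\end{equation}
Let $\chi'$ be such that $K_2Q\equiv\chi'K_2Q$ for all small cutoffs $Q$ at
$m$. Suppose that there is no $m''$ as claimed. We can then cover the compact
set $\{x\in\supp\chi',\ |\xi|\leq R\}$ by the interiors of finitely many sets
$\{Q_i=1\}$, and choose small cutoffs $Q'$, $Q$ at $m'$, $m$, so that for each
$i$ a slightly larger cutoff $\tilde Q_i$ satisfies
$Q'K_1\tilde Q_i\equiv0$ or $\tilde Q_iK_2Q\equiv0$. Insert
\[
\Id=\sum_iQ_i\prod_{j<i}(\Id-Q_j)+\prod_i(\Id-Q_i)
\]
in the middle of $Q'K_1K_2Q$. Every term of the sum gives $O(h^\infty)$. If
$x\in\supp\chi'$ and $a=a(x)$, the full symbol of the last product vanishes
near $\{x\}\times\{|\xi_a|\leq R\}$, uniformly in $\xi^a$. By \eqref{eq:ell}
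and a partition of unity, this product annihilates $\chi'f(H)$ modulo
$O(h^\infty)$. So $(m',m)\notin\WF(K_1K_2)$.
\end{proof}

\section{Propagation of singularities}\label{sec:prop}
Fix $\lambda\in\R$. If $f=1$ on $\supp f_1$, then Lemma~\ref{lem:comp} gives
$\WF(U(t)f_1(H))\subset\WF(U(t)f(H))$. Let
\[
\cC_t=\bigcap_f\WF(U(t)f(H)),
\]
the intersection being over all $f$ equal to $1$ near $\lambda$.

\begin{prop}\label{prop:prop}
If $T>0$ and $(m',m)\in\cC_T$, then there is a ray of energy $\lambda$ on
$[0,T]$ with $(x(0),\xi(0))=m$ and $(x(T),\xi(T))=m'$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:comp} and the compactness of the set of possible
intermediate points,
\begin{equation}\label{eq:semi}
\cC_{t+s}\subset\cC_t\circ\cC_s .
\end{equation}
Next, let $t>0$ and $((x',\xi'),(x,\xi))\in\cC_t$. Then $|x'-x|\leq vt$ by
Lemma~\ref{lem:local}(a). Suppose that the closed ball of radius $2vt$ about
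$x$ lies in $O_a$. By Lemma~\ref{lem:local}(b) we may replace $U(t)f(H)$ by
$U_a(t)f(H_a)$. The operator $f(H_a)$ is pseudolocal in $x$ and commutes with
$p_a$, and $U_a(t)$ transports pseudo-differential operators in $(x_a,p_a)$ by
the free flow. Hence
\begin{equation}\label{eq:cons}
\pi_a\xi'=\pi_a\xi,\qquad x_a'=x_a+2t\pi_a\xi .
\end{equation}
Let $\sigma=\lambda-|\pi_a\xi|^2$, and let $f_1=1$ near $\sigma$. If $f$ and
$g$ have small supports around $\lambda$ and $\pi_a\xi$, then
$f(H_a)g(p_a)=f_1(H^a)f(H_a)g(p_a)$. So Lemma~\ref{lem:escape} shows that
\begin{equation}\label{eq:esc}
\sigma\notin\Lambda_a'\quad\Longrightarrow\quad
\max(|x^a|,|x'^a|)\geq\nu(\sigma)\,t .
\end{equation}

Now put $m(0)=m$ and $m(T)=m'$, and bisect $[0,T]$ repeatedly, choosing a
point of $\dot T$ at each new midpoint by \eqref{eq:semi}. This defines
$m(t)=(x(t),\xi(t))$ at all dyadic points of $[0,T]$, in such a way that
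\[
(m(t),m(s))\in\cC_{t-s}\quad\text{for every dyadic interval }[s,t],
\text{ of every generation.}
\]
Thus $x(t)$ extends to a Lipschitz curve. On a compact interval during which
$x(t)\in O_a$, \eqref{eq:cons} applies to all sufficiently short dyadic
subintervals. This proves Definition~\ref{def:ray}(i). It also shows that the
momentum of the curve at the dyadic points, in particular at $0$ and $T$, is
the chosen $\xi(t)$.

For almost every $t$, with $a=a(x(t))$, we have $x^a(s)=o(|s-t|)$ as
$s\to t$. So $|x^a|=o(|J|)$ at both ends of the dyadic intervals $J$ which
shrink to $t$. On these intervals $\sigma=\lambda-|\xi(t)|^2$ does not depend
on $J$. By \eqref{eq:esc}, $\sigma\in\Lambda_a'$. This proves (ii).
\end{proof}

Two rays which end and start at the same point of $\dot T$ can be joined to
form a ray, since they have the same tangential momenta there.

\section{The factorization of the scattering operator}\label{sec:fact}
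We first show that the interaction between clusters can be ignored along a
stable segment. This is Cook's argument, but the clusters need not be bound.

\begin{lemma}\label{lem:Cook}
Let $x\in X_c'$, $\xi\in X_c$ and $\lambda-|\xi|^2\leq\inf\Lambda_c$. Let
$J\ni0$ be a closed interval such that $x+2s\xi\in X_c'$ for $s\in J$. If $J$
is unbounded, assume also that $\xi\in X_c'$. If $f$ and the cutoff $Q$ at
$(x,\xi)$ have sufficiently small supports, then uniformly for $s\in J$
\[
U(s)f(H_c)Q\equiv U_c(s)f(H_c)Q .
\]
If $J=\pm[0,\infty)$, then $W^\pm(W_c^\pm)^*f(H_c)Q\equiv f(H_c)Q$.
\end{lemma}

\begin{proof}
There is $\delta>0$ such that, for $s\in J$, the point $x+2s\xi$ has distance
at least $10\delta(1+|s|)$ from every $X_b$ with $b\not\leq c$. For small
supports, $f(H_c)Q\equiv Kf(H_c)Q$ with
\[
K=g_1(p_c)\chi_1(x_c)\otimes f_1(H^c)\chi_2(x^c).
\]
Here $g_1$, $\chi_1$, $\chi_2$ are supported within $\delta$ of $\xi$, $x$,
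$0$ respectively, and $\supp f_1\subset(-\infty,\inf\Lambda_c+\delta^2)$.

The operator $U_c(s)K$ is a tensor product. We claim that, up to errors
$O(h^N(1+|s|)^{-N})$, the range of its first factor is supported within
$3\delta(1+|s|)$ of $x+2s\xi$, and that of the second in
$|x^c|\leq4\delta(1+|s|)$. The first statement is non-stationary phase. For a
fixed $s$, the second follows from Proposition~\ref{prop:prop} for $H^c$,
Lemma~\ref{lem:convex}(b), and a finite covering of the energies and of phase
space. For $|s|\leq1$ it holds uniformly, by using finitely many times and
Lemma~\ref{lem:local}(a). For $|s|\geq1$, rescale so that the time is $\pm1$
and the semiclassical parameter is $h/|s|$.

Since the potentials are Schwartz, it follows that
$\|I_cU_c(s)K\|=O(h^N(1+|s|)^{-N})$ for every $N$. Duhamel's formula gives the
first assertion. By completeness for $H_c$, $U(-s)U_c(s)$ converges strongly
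to $W^\pm(W_c^\pm)^*$ as $s\to\pm\infty$, which gives the second.
\end{proof}

Let $q(t)=y+2t\xi$ and $q'(t)=y'+2t\xi'$ be trajectories of energy $\lambda$
in discrete channels $\alpha=(c,\varepsilon)$ and $\beta=(c',\varepsilon')$.
Take $T$ so large that $q(t)\in X_c'$ for $t\leq-T$ and $q'(t)\in X'_{c'}$ for
$t\geq T$, and put $m_-=(q(-T),\xi)$, $m_+=(q'(T),\xi')$. By
Lemma~\ref{lem:convex}(c), $\Gamma(q',q)$ can be identified with the set of
rays on $[-T,T]$ from $m_-$ to $m_+$.

Let $B$ and $B'$ be as in the introduction. The eigenfunctions of the channel
are concentrated at $|x^c|=O(h)$. Therefore, given $f$ and a cutoff $Q_-$ at
$m_-$, both $f(H)$ and $Q_-$ act as the identity on $U_c(-T)B$, modulo
$O(h^\infty)$, once the support of the symbol of $B$ is small. The same holds
for $B'$ and a cutoff $Q_+$ at $m_+$. Since $W_c^\pm$ is the identity on
$\cH_\alpha$, Lemma~\ref{lem:Cook} and the intertwining property give
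\begin{equation}\label{eq:finite}
B'SB\equiv B'U_{c'}(-T)\;Q_+U(2T)f(H)Q_-\;U_c(-T)B .
\end{equation}

Our first consequence is the upper bound of \cite{V1,V2}, for the present
class of potentials. In polar coordinates the kernel of $S_{\beta\alpha}$ has
the form $\delta(E'-E)K(E,\omega',\omega)$, where $E$ is the energy and
$\omega$, $\omega'$ are directions.

\begin{cor}\label{cor:fixed}
If $\Gamma(q',q)=\emptyset$, then $S=0$ microlocally at $(q',q)$. Over regular
directions and energies outside $\Lambda_1'$, $\WF(K)$ contains no multiple
of $dE$. So there $K$ is a smooth function of $E$ with values in
distributions.
\end{cor}

\begin{proof}
The first statement follows from \eqref{eq:finite} and
Proposition~\ref{prop:prop}. A non-zero multiple of $dE$ corresponds to
trajectories $q(t)=2t\xi$ and $q'(t)=2(t-\theta)\xi'$ with $\theta\neq0$. By
Lemma~\ref{lem:convex}(c), a ray from $q$ to $q'$ would be at the origin at
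both times $0$ and $\theta$. This contradicts Lemma~\ref{lem:convex}(a).
\end{proof}

This defines $S_{\beta\alpha}(\lambda)$ for every $\lambda\notin\Lambda'_1$.
Fix a trajectory $q$ along a line $\ell$, and let $q'_\theta$, $\theta\in\R$,
be the trajectories along a line $\ell'$. The covectors of $K$ at $E=\lambda$
which restrict to $(\ell',\ell)$ correspond to the pairs $(q'_\theta,q)$. So
the restriction theorem \cite[Theorem 8.2.4]{Hor} has the following
consequence.
\begin{quote}
(R)\quad If two operators with kernels as in Corollary~\ref{cor:fixed} agree
microlocally at $(q_\theta',q)$ for every $\theta$, then their restrictions to
the energy $\lambda$ agree microlocally near $(\ell',\ell)$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:fact}]
Write $\Gamma=\Gamma(q',q)$. Increase $v$, if necessary, so that it exceeds
the speeds of the rays in $\Gamma$. Let $\mathcal T\subset(-T,T)$ be the
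finite set of their vertex times. Choose $\delta>0$ so that the intervals
$[s-\delta,s+\delta]$, $s\in\mathcal T$, are disjoint and lie in $(-T,T)$, and
so that the closed ball of radius $4v\delta$ about each vertex $x_j$ lies in
$O_{a_j}$. Let $t_1<\dots<t_M$ be the endpoints of these intervals, together
with enough further times outside them to distinguish the rays of $\Gamma$
from one another.

Let $\mathcal M_i\subset\dot T$ be the finite set of points occupied by the
rays of $\Gamma$ at time $t_i$. Choose cutoffs $Q_m$ at the points
$m\in\mathcal M_i$, with disjoint supports for each $i$, and put
$G_i=\sum_{m\in\mathcal M_i}Q_m$. We take the supports small enough for the
applications of Lemmas~\ref{lem:local} and \ref{lem:Cook} below. The function
$f$ is chosen afterwards, and $Q_\pm$, $B$, $B'$ last.

\emph{Step 1: insertion of the cutoffs.} In \eqref{eq:finite} we may replace
$f$ by $f^{2M}$. Split $U(2T)$ at the times $t_i$, and insert at each of them
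\[
f(H)^2=\sum_{m\in\mathcal M_i}f(H)Q_mf(H)+f(H)(\Id-G_i)f(H).
\]
Expand the product. Suppose that $(m_+,m_-)$ belongs to the wave front set of
one of the resulting terms for functions $f$ with arbitrarily small support.
By Lemma~\ref{lem:comp} and compactness, there is then a chain of points
$m_-,m_1,\dots,m_M,m_+$ in which consecutive points are related by the
corresponding $\cC_t$. Moreover, $m_i\in\supp Q_m$ if the $i$th factor is
$Q_m$, while $G_i$ is not equal to $1$ near $m_i$ if the $i$th factor is
$\Id-G_i$.

By Proposition~\ref{prop:prop}, the chain lies on a ray of $\Gamma$, so
$m_i\in\mathcal M_i$. Hence no factor $\Id-G_i$ occurs, and the $i$th factor
is $Q_{m_i}$. It follows that, for $f$ of small support, the only terms which
contribute to \eqref{eq:finite} are those indexed by the rays of $\Gamma$, and
each ray occurs once.

\emph{Step 2: the term of one ray.} Fix $\gamma\in\Gamma$. Its term is a
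product of steps. Each step is $f(H)U(t'-t)f(H)$, placed between cutoffs $Q'$
and $Q$ at the points of $\gamma$ at consecutive times $t'>t$. Next to a
cutoff over $X_c'$ we may replace $f(H)$ by $f(H_c)$. If $\gamma$ has no
vertex in $[t,t']$, then Lemma~\ref{lem:Cook} replaces $U(t'-t)$ by
$U_c(t'-t)$, where $X_c'$ contains the segment.

Suppose instead that $[t,t']=[s_j-\delta,s_j+\delta]$, and write $a=a_j$,
$c=c_{j-1}$, $c'=c_j$. By Lemma~\ref{lem:local}(b), the step equals
\[
Q'f(H_{c'})U_a(t'-t)f(H_c)Q
\]
modulo $O(h^\infty)$. Every plane $X_b$ with $b\leq a$ contains $x_j$. If also
$b\not\leq c$, it does not contain the incoming segment. So it does not
contain $\xi_{j-1}$, and it meets the line of that segment only at $x_j$.
Thus Lemma~\ref{lem:Cook} applies to $H_a$ on the whole backward half-line,
and likewise on the whole forward half-line of the outgoing segment. We may
therefore insert $W_a^-(W_c^-)^*$ to the right of $U_a(t'-t)$, and
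$W_{c'}^+(W_a^+)^*$ to its left. By the intertwining property, the step
becomes
\[
Q'f(H_{c'})U_{c'}(t')\;W_{c'}^+S_a(W_c^-)^*\;U_c(-t)f(H_c)Q .
\]

We now multiply the steps together. The factors belonging to the $j$th segment
form a localizer $B_j$, and so the term of $\gamma$ in \eqref{eq:finite} is
\[
B'B_kW_{c_k}^+S_{a_k}(W^-_{c_{k-1}})^*B_{k-1}W^+_{c_{k-1}}\cdots
S_{a_1}(W^-_{c_0})^*B_0B .
\]
For small supports, $B_0B\equiv B$ and $B'B_k\equiv B'$. The wave operators
next to them act as the identity. This proves \eqref{eq:fact}.
\end{proof}

Suppose that the $j$th segment lies in the discrete channel $\alpha_j$. Since
$\varepsilon_j$ is isolated, $g(p_{c_j})f(H_{c_j})(\Id-P_{\alpha_j})=0$ for
small supports. Hence $B_j\equiv P_{\alpha_j}B_jP_{\alpha_j}$ and
$\tilde B_j\equiv B_j$. This is a semiclassical pseudo-differential operator
on $X_{c_j}$. It is microsupported near the straight continuation $q_j$ of the
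segment, and it equals the identity near $q_j$.

\section{Fourier integral operators}\label{sec:FIO}
Since $S_a=S^a\otimes\Id$, our choice of the measures $d\mu$ gives
\begin{equation}\label{eq:dirint}
S_a(E)=\int^\oplus S^a(E-|\zeta_a|^2)\,d\zeta_a .
\end{equation}
This holds at first for almost every $E$. By Corollary~\ref{cor:fixed},
applied to $H_a$ and $H^a$, it holds for every $E\notin\Lambda_a'$ over the
directions which are regular for $H_a$.

\begin{proof}[Proof of Theorem~\ref{thm:FIO}]
Let $\gamma$ be one of the rays. None of its vertices is the origin. Indeed, a
segment which ends at the origin is radial, so it has no other vertex, and
then $\ell$ would pass through the origin.

\emph{Step 1: a single vertex.} Let $a=a_j$. If $a$ is binary, then
$S^a(\sigma)-\Id$ is a constant multiple of the operator with kernel
\begin{equation}\label{eq:T}
\big\langle(V_a-V_a(H^a-\sigma-i0)^{-1}V_a)e^{i\eta\cdot x},
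e^{i\eta'\cdot x}\big\rangle,\qquad|\eta|^2=|\eta'|^2=\sigma,
\end{equation}
in unscaled variables. This is smooth in $\sigma>0$ and the directions.

If the vertex is diffractive, apply Corollary~\ref{cor:fixed} to $H^a$. The
momenta $\pi^a\xi_{j-1}$ and $\pi^a\xi_j$ are regular for $H^a$. Over them,
and at the energy $\sigma_j$, the wave front set of the kernel can only
contain multiples of $d\sigma$, by the definition of a diffractive vertex.
These are excluded because $\sigma_j\notin\Lambda_a'$. So the kernel is
jointly smooth in the energy and the directions near this point.

In both cases \eqref{eq:dirint} shows that, for momenta near
$(\xi_j,\xi_{j-1})$ and $E$ near $\lambda$, $S_a(E)$ agrees with an operator
$F_j(E)$ whose kernel is
\[
\delta(\pi_a(\zeta'-\zeta))\,\kappa_j(E,\zeta',\zeta),
\]
with $\kappa_j$ smooth and of small support. At an undeflected binary vertex
the identity must be added. We expand the products accordingly, and in each
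term we delete the vertices at which the identity is taken. What follows
applies to each of the resulting polygons.

Since $\pi^a\xi_j$ and $\pi^a\xi_{j-1}$ are non-zero, the equation
$\pi_a\zeta'=\pi_a\zeta$ defines a smooth submanifold of codimension $n_a$ in
the product of the two spheres. So $F_j(E)$ is a classical Fourier integral
operator, depending smoothly on $E$, whose order is the $j$th term of
\eqref{eq:order}. Its canonical relation is the twisted conormal bundle of
this submanifold. It consists of the pairs of lines which pass through a
common point of $X_a\setminus0$ and have the same tangential momentum.

\emph{Step 2: transversality.} Let $A_0$ be a pseudo-differential operator of
order zero on $\Sigma_\alpha$, microsupported in a small conic neighborhood of
$\ell$ and equal to the identity near $\ell$. Put
\[
F_\gamma(E)=F_k(E)\cdots F_1(E)A_0 .
\]
Consider a chain of lines, related by the successive canonical relations,
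whose first line is close to $\ell$. All its momenta are close to those of
$\gamma$, and each line is not parallel to the plane of the next vertex. By
induction, all its vertices are close to those of $\gamma$. In particular
$x_{j+1}-x_j=\tau_j\xi_j$ with $\tau_j>0$.

The composition is transversal if every infinitesimal variation of such a
chain which fixes the first and last lines is trivial. Such a variation
satisfies $\delta x_j\in X_{a_j}$, $\xi_j\cdot\delta\xi_j=0$ and
$\pi_{a_j}(\delta\xi_j-\delta\xi_{j-1})=0$. Also $\delta x_1=\delta x_k=0$,
because $\xi_0\notin X_{a_1}$ and $\xi_k\notin X_{a_k}$. From
$\delta x_{j+1}-\delta x_j=\delta\tau_j\,\xi_j+\tau_j\,\delta\xi_j$ we get, by
summation by parts,
\[
\sum_{j=1}^{k-1}\tau_j|\delta\xi_j|^2=
\sum_{j=1}^{k-1}\delta\xi_j\cdot(\delta x_{j+1}-\delta x_j)=0 .
\]
So all $\delta\xi_j$ vanish. Since $\xi_j\notin X_{a_{j+1}}$, all
$\delta x_j$ vanish too. The same argument applies to each partial product. By
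the composition theorem \cite[Theorem 25.2.3]{Hor}, with excess zero,
$F_\gamma(E)$ is a smooth family of Fourier integral operators with the stated
order, canonical relation and principal symbol. Microlocally near $\ell$, the
kernel of $F_\gamma(\lambda)$ is \eqref{eq:Cut}.

\emph{Step 3: comparison with $S$.} Let $\bF_j$ and $\bF_\gamma$ be the direct
integrals of $F_j(E)$ and $F_\gamma(E)$ over energies near $\lambda$. The
canonical relation of $\bF_j$ consists of the pairs of trajectories which meet
in $X_{a_j}$ at the same time, with equal energies and tangential momenta. Fix
$q$ along $\ell$, and translate $\gamma$ in time so that it starts on $q$. It
then ends on $q'_{\theta}$ for some $\theta=\theta_\gamma$.

By Step 2 and Lemma~\ref{lem:unique}, the only chain of these relations from
$q$ to any $q'_\theta$ is the sequence $q_j$ given by $\gamma$ itself. Hence
$\bF_\gamma=0$ microlocally at $(q'_\theta,q)$ if $\theta\neq\theta_\gamma$.
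At $(q'_{\theta_\gamma},q)$, we may insert the operators $\tilde B_j$ between
the factors, since they equal the identity near $q_j$. They confine the
momenta to small sets, so we may then replace $\bF_j$ by $S_{a_j}$. We obtain
the term of $\gamma$ in \eqref{eq:fact}. By Theorem~\ref{thm:fact},
$S=\sum_\gamma\bF_\gamma$ microlocally at $(q'_\theta,q)$ for every $\theta$.
Now (R) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
The binary planes have codimension $d$, and the other proper planes have
codimension at least $2d$. Consider an elastic polygon with free segments and
binary vertices, which comes in along a line $\ell$ and ends at a point $x_*$
of a non-binary proper plane. Let $Z$ be the closure of the set of all such
$\ell$. By Lemma~\ref{lem:finite}, only finitely many sequences of planes
occur, so $Z$ is conic and semi-algebraic.

For a given non-empty sequence of binary planes, Lemma~\ref{lem:unique} shows
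that the polygon is determined by its first vertex, by $x_*$, and by the
incoming normal momentum at the first vertex. The last lies on a sphere of
dimension $d-1$. So these lines form a set of dimension at most
\[
(n-d)+(n-2d)+(d-1)=(2n-2)-(2d-1).
\]
If there is no binary vertex, the dimension is at most $(n-2d)+(n-1)$, which
is the same number. Taking the closure does not increase the dimension.

Now consider any ray which comes in along $\ell\notin Z$. It is straight until
it meets a plane. If it arrives freely at a point of a binary stratum, then
its internal energy there is positive, hence not in $\Lambda_a'$. By
Definition~\ref{def:ray}(ii), the ray is then elastic and free nearby. By
Lemma~\ref{lem:finite} these vertices do not accumulate, and since
$\ell\notin Z$ no other plane is reached. So the ray is a polygon with free
segments and elementary binary vertices. By Lemmas~\ref{lem:unique} and
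\ref{lem:finite}, finitely many such rays end on $\ell'$, and
Theorem~\ref{thm:FIO} applies.
\end{proof}

\begin{rem}\label{rem:linked}
Consider a polygon with free segments and binary vertices, in which
consecutive colliding pairs share exactly one particle. Suppose that on each
inner segment the relative velocities $w_j$, $w'_j\in\R^d$ of the previous and
of the next colliding pair are not orthogonal. Then the generic nearby polygon
with the same vertex planes has $\ell\notin Z$.

To see this, consider a variation which fixes $\ell$. Then $\delta x_1=0$, and
$\delta\xi_1\in X^{a_1}$ is a change $\delta w_1$ of $w_1$ with
$w_1\cdot\delta w_1=0$. The condition $\delta x_2\in X_{a_2}$ reads
$\delta\tau_1w_1'+C\tau_1\delta w_1=0$, with $C\neq0$ depending on the masses.
Pairing with $w_1$ gives $\delta\tau_1=0$, and then $\delta w_1=0$. Continuing
in this way, we find that only the last outgoing momentum can vary. So the
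incoming lines of the family fill a submanifold of codimension $d-1$, which is
less than $2d-1$.
\end{rem}

\section{The inverse problem}\label{sec:inv}
We only need rays with one vertex, but this vertex need not be elementary.

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $a\neq0,1$, and let $\xi,\xi'\in\Sigma_0'(\lambda)$ satisfy
$\pi_a\xi=\pi_a\xi'$. We first show that
\begin{equation}\label{eq:claim}
D\text{ is smooth near }(\xi',\xi)\quad\Longrightarrow\quad
S_a(\lambda)_{00}=\tilde S_a(\lambda)_{00}\text{ near }(\xi',\xi).
\end{equation}

If $b\not\leq a$, the restriction of $\pi^b$ to $X_a$ has rank
$n_a-\dim(X_a\cap X_b)\geq2$. So we can choose $x\in X_a'$ such that
$\pi^bx\notin\R\pi^b\xi\cup\R\pi^b\xi'$ for all these $b$. The lines
$\ell=x+\R\xi$ and $\ell'=x+\R\xi'$ then meet the proper planes only at $x$.

By Lemma~\ref{lem:convex}(c), a ray from $\ell$ to $\ell'$ follows $\ell$
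until it arrives at $x$, and it follows $\ell'$ from a time at which it leaves
$x$. The function $x(t)\cdot\xi(t)$ equals $x\cdot\pi_a\xi$ at both of these
times. It is strictly increasing, because $\lambda>0$, so the two times
coincide. Thus there is exactly one ray from $\ell$ to $\ell'$, and it has the
single vertex $x$. This holds for $H$, $H_a$, $\tilde H$ and $\tilde H_a$
alike, regardless of their bound states. By Theorem~\ref{thm:fact},
Corollary~\ref{cor:fixed} and (R), we have
$S_{00}(\lambda)=S_a(\lambda)_{00}$ microlocally near $(\ell',\ell)$, and
similarly for $\tilde H$.

So if $D$ is smooth near $(\xi',\xi)$, then
$D_a=S_a(\lambda)_{00}-\tilde S_a(\lambda)_{00}$ is microlocally smooth near
$(\ell',\ell)$. Let $g$, $g'$ be smooth functions supported close to $\xi$,
$\xi'$. The families $e^{-ix\cdot\zeta/h}g(\zeta)$ and
$e^{-ix\cdot\zeta/h}g'(\zeta)$ are microlocalized near $\ell$ and $\ell'$.
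Since $x\in X_a$, \eqref{eq:dirint} shows that $D_a$ commutes with
$e^{-ix\cdot\zeta/h}$. Hence
\[
\langle D_ag,g'\rangle=\langle D_ae^{-ix\cdot\zeta/h}g,
e^{-ix\cdot\zeta/h}g'\rangle=O(h^\infty).
\]
The left side does not depend on $h$, so it vanishes. This proves
\eqref{eq:claim}. By \eqref{eq:dirint} and continuity in the energy, the
kernels of $S^a_{00}(\sigma)$ and $\tilde S^a_{00}(\sigma)$ then agree near
$(\pi^a\xi',\pi^a\xi)$, where $\sigma=|\pi^a\xi|^2$.

To prove (i), let $\sigma\in(0,\lambda)$, and let $\eta,\eta'\in X^a$ be
regular for $H^a$, with $|\eta|^2=|\eta'|^2=\sigma$. By the rank condition, for
almost every $\xi_a\in X_a$ with $|\xi_a|^2=\lambda-\sigma$, both
$\xi=\xi_a+\eta$ and $\xi'=\xi_a+\eta'$ are regular. So the kernels of
$S^a_{00}(\sigma)$ and $\tilde S^a_{00}(\sigma)$ agree over all regular
directions. Both operators are contractions, so they are equal.

In (ii), \eqref{eq:claim} applies to all pairs $(\xi',\xi)$ with
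$\pi_a\xi'=\pi_a\xi$ which are close to the given point of the diagonal. So
the amplitudes \eqref{eq:T} of $V_a$ and $\tilde V_a$ agree on a non-empty
open set of energies and directions. We conclude by two standard facts of
two-body scattering. First, for an exponentially decaying potential,
\eqref{eq:T} is real analytic in $\sigma>0$ and the two directions. As
$\dim X^a\geq2$, these variables range over a connected manifold, so the two
amplitudes agree everywhere. Second, if $\sigma\to\infty$ with $\eta'-\eta$
fixed, then \eqref{eq:T} tends to $\hat V_a(\eta'-\eta)$, because the weighted
resolvent tends to zero. Hence $V_a=\tilde V_a$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo} A. Bommier, \emph{Propri\'et\'es de la matrice de diffusion,
2-amas--$k$-amas, pour les probl\`emes \`a $N$ corps \`a longue port\'ee},
Ann. Inst. H. Poincar\'e Phys. Th\'eor. 59 (1993).
\bibitem{BFK} D. Burago, S. Ferleger and A. Kononenko, \emph{Uniform estimates
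on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147
(1998).
\bibitem{Cu} R. E. Cutkosky, \emph{Singularities and discontinuities of
Feynman amplitudes}, J. Math. Phys. 1 (1960).
\bibitem{DG} J. Derezi\'nski and C. G\'erard, \emph{Scattering theory of
classical and quantum $N$-particle systems}, Springer, 1997.
\bibitem{EW} V. Enss and R. Weder, \emph{The geometrical approach to
multidimensional inverse scattering}, J. Math. Phys. 36 (1995).
\bibitem{FKM} J. F\'ejoz, A. Knauf and R. Montgomery, \emph{Lagrangian
relations and linear point billiards}, Nonlinearity 30 (2017).
\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of
positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys.
87 (1982).
\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body
short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
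\bibitem{Has} A. Hassell, \emph{Distorted plane waves for the 3 body
Schr\"odinger operator}, Geom. Funct. Anal. 10 (2000).
\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial
differential operators I--IV}, Springer, 1983--1985.
\bibitem{HSS} W. Hunziker, I. M. Sigal and A. Soffer, \emph{Minimal escape
velocities}, Comm. Partial Differential Equations 24 (1999).
\bibitem{Ia} D. Iagolnitzer, \emph{The S matrix}, North-Holland, 1978.
\bibitem{IS} D. Iagolnitzer and H. P. Stapp, \emph{Macroscopic causality and
physical region analyticity in S-matrix theory}, Comm. Math. Phys. 14 (1969).
\bibitem{MVW} R. Melrose, A. Vasy and J. Wunsch, \emph{Diffraction of
singularities for the wave equation on manifolds with corners}, Ast\'erisque
351 (2013).
\bibitem{MZ} R. Melrose and M. Zworski, \emph{Scattering metrics and geodesic
flow at infinity}, Invent. Math. 124 (1996).
\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, \emph{Spectral analysis of
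$N$-body Schr\"odinger operators}, Ann. of Math. 114 (1981).
\bibitem{SS} I. M. Sigal and A. Soffer, \emph{The $N$-particle scattering
problem: asymptotic completeness for short-range systems}, Ann. of Math. 126
(1987).
\bibitem{Sk1} E. Skibsted, \emph{Smoothness of $N$-body scattering
amplitudes}, Rev. Math. Phys. 4 (1992).
\bibitem{UV} G. Uhlmann and A. Vasy, \emph{Low energy inverse problems in
three-body scattering}, Inverse Problems 18 (2002).
\bibitem{V3} A. Vasy, \emph{Structure of the resolvent for three-body
potentials}, Duke Math. J. 90 (1997).
\bibitem{V1} A. Vasy, \emph{Propagation of singularities in many-body
scattering}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001); arXiv:math/9906161.
\bibitem{V2} A. Vasy, \emph{Propagation of singularities in many-body
scattering in the presence of bound states}, J. Funct. Anal. 184 (2001).
\bibitem{V4} A. Vasy, \emph{Geometry and analysis in many-body scattering},
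in: Inside out: inverse problems and applications, MSRI Publ. 47, Cambridge
University Press, 2003.
\end{thebibliography}
\end{document}
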